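\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\title{Hodge-to-de Rham degeneration for analytic categories in residue characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\on}{\operatorname}
\newcommand{\HH}{\on{HH}}
\newcommand{\THH}{\on{THH}}
\newcommand{\Nuc}{\on{Nuc}}
\newcommand{\Mot}{\on{Mot}}
\newcommand{\Mod}{\on{Mod}}
\newcommand{\Ind}{\on{Ind}}
\newcommand{\ch}{\on{ch}}
\newcommand{\Kth}{\mathrm{K}}
\newcommand{\Log}{\on{Log}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
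\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\begin{abstract}
Let $K$ be a complete non-archimedean field of residue characteristic $0$, such as $\mathbb{C}((t))$ or the Novikov field. We prove that the circle acts trivially on the Hochschild homology of every smooth and proper dualizable category over nuclear $K$-modules, both in the $\Z$-graded and in the $\Z/2$-graded case. This is the degeneration conjecture of Kontsevich--Soibelman for analytic categories over such fields. Neither a compact generator nor a model over the valuation ring is assumed.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The main result of this paper is a degeneration theorem for Hochschild homology in analytic geometry. Wu \cite{Wu} has shown that the Tate construction on the Hochschild homology of an analytic ring is filtered by Hodge completed derived de Rham cohomology, and has used this to reconstruct $\on{B}_{\on{dR}}^+$-cohomology. The Tate spectral sequence
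\begin{equation}\label{tate}
\HH_*[u^{\pm1}]\Longrightarrow \on{HP}_*
\end{equation}
therefore plays the role of the Hodge-to-de Rham spectral sequence. It is defined for every dualizable category over the base, so one can ask whether it degenerates for all smooth and proper ones.

For dg categories over a field of characteristic $0$, this was conjectured by Kontsevich--Soibelman \cite{KS} and proved by Kaledin \cite{Kal}, with a second proof by Mathew \cite{Mathew}. The $p$-adic Hodge theory of such categories is developed in \cite{Matsumoto}. These works concern $\Z$-graded categories with a compact generator. In the $\Z/2$-graded case, which is the one relevant to Fukaya categories, degeneration is taken as a hypothesis in \cite[section 6.1]{Chen}. On the analytic side, Scholze \cite{Scholze} proved degeneration for smooth proper rigid spaces over $p$-adic fields, without any projectivity assumption. The category of nuclear modules on a rigid space need not be compactly generated, see \cite{Montagnani}, so the categorical theorems do not apply to it. We prove a theorem which requires neither a space nor a compact generator, over fields of residue characteristic $0$. It is a non-archimedean phenomenon, since degeneration fails for compact complex manifolds.

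Let us explain the difficulty. The proofs of Kaledin and Mathew begin by descending the category to a finitely generated ring and reducing it modulo a large prime $p$. An analytic category over $\mathbb{C}((t))$ depends on infinitely many coefficients, and every prime may occur in their denominators. Only a truncation modulo $t^N$ can be reduced, and $N$ has to be chosen before $p$. Moreover, a truncation is smooth and proper only up to an error $t^c$. The Frobenius turns this error into $t^{pc}$, which is far beyond the precision $t^N$.

We proceed as follows. Using Schur functors, we reduce to showing that a dualizable motive $M$ with $\on{HP}(M)=0$ has $\HH(M)=0$. If $\HH(M)\neq0$, the Dundas--McCarthy theorem shows that a certain universal class $\lambda$, a higher version of the unit $1+\epsilon$, is the trace of a $K$-theory class of $M^\vee\otimes M$. If also $\on{HP}(M)=0$, the Chern character of $\lambda$ modulo $p$ is then killed by $t^{Cp}$ in a suitable range, for a constant $C$ independent of $N$ and $p$. But $d\log(1+\epsilon)$ is not exact modulo $p$, and cyclic homology of a truncation modulo $t^N$ sees the base modulo $t^{Np}$. This is a contradiction once $N>C$.

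The Dundas--McCarthy theorem is about the absolute Hochschild homology of an abstract category. To apply it we need to identify this with an analytic invariant, which is where Hochschild homology of analytic rings enters. We also need to remove the Kodaira--Spencer obstructions coming from the differentials of the base, which we do with an acyclic group.

Here are the precise statements. Throughout, $K$ is a complete non-archimedean field whose valuation ring $O$ contains $\Q$, and $t$ is a pseudo-uniformizer.

\begin{theorem}\label{main}
Let $R$ be $K$, or $K[v^{\pm1}]$ with $v$ of degree $2$. Let $\C$ be a smooth and proper dualizable $\Nuc(R)$-linear category, or more generally a dualizable localizing motive over $\Nuc(R)$.

(1) The $R$-module $\HH(\C/R)$ is perfect and its circle action is trivial. In particular, the spectral sequence \eqref{tate} degenerates.

(2) For any morphism $\C\to\C'$ of such objects, the cokernel of $\on{HC}^-_*(\C/R)\to\on{HC}^-_*(\C'/R)$ is free over $\pi_*R^{hS^1}$. In other words, the induced map on $\on{HP}_*$ is strict for the Hodge filtration.
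\end{theorem}

As in the classical situation, this gives a statement in families.

\begin{theorem}\label{families}
Let $A$ be a $K$-affinoid algebra, not necessarily reduced, and $\C$ a smooth and proper dualizable $\Nuc(A)$-linear category. Then every $\HH_i(\C/A)$ is a finite projective $A$-module, and \eqref{tate} degenerates.
\end{theorem}

The identification of absolute Hochschild homology mentioned above is the following.

\begin{theorem}\label{loops}
The loop category $\Nuc(O)\otimes_{\Nuc(O)\otimes\Nuc(O)}\Nuc(O)$ is the category of nuclear modules over $\HH(O/\Q)^\wedge_t$.
\end{theorem}

The algebra $\HH(O/\Q)^\wedge_t$ is the Hochschild homology of the analytic ring $(O,\Z)_\blacksquare$ over $\Z_\blacksquare$ in the sense of \cite{Wu}. Theorem \ref{loops} is a version with coefficients of the continuity of Hochschild homology of nuclear modules, due to C\'ordova Fedeli \cite{Cor} and Efimov \cite{E25}, and the idea of deducing continuity from commutation with products is theirs.

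We use several other known ideas. Reduction modulo $p$ goes back to Deligne--Illusie \cite{DI}, and the use of the cyclotomic Frobenius to \cite{Kal} and \cite{Mathew}. The gain of precision from $t^N$ to $t^{Np}$ is the usual crystalline one. Refined localizing invariants, which give access to generic fibres, are due to Efimov and Scholze, see \cite{Erig} and \cite{MW}. To our recollection they have also announced an application of these, by reduction modulo $p$, to the monodromy of dg categories over $\mathbb{C}((t))$.

\begin{remark}
Base change from a field $k$ of characteristic $0$ to $k((t))$ recovers Kaledin's theorem, together with its $\Z/2$-graded form. Our argument needs arbitrarily large auxiliary primes, so it does not treat $p$-adic base fields.
\end{remark}

\subsection*{Conventions}
We use light condensed mathematics and homological gradings. We write $\Gamma$ for the spectrum of maps from the unit, $\Kth$ for non-connective continuous $K$-theory, and $u\in\pi_{-2}\Z^{hS^1}$ for a generator. For a $\Z$-linear object $X$ with circle action, $X/u^r$ is the cofiber of $u^r:\Sigma^{-2r}X\to X$. Note that $X^{hS^1}/u^r$ is the limit of $X$ over $\mathbb{CP}^{r-1}$, which is a finite limit. For a ring $R$ we put $R_v=R\otimes_\Z\Z[v^{\pm1}]$. Ind-completions of large categories are formed in a larger universe.

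\section{Nuclear modules and localizing motives}

We recall the facts we need. Let $Q=O\otimes_{\Z_\blacksquare}\prod_{\mathbb{N}}\Z$ be the compact projective generator of $D((O,\Z)_\blacksquare)$. Its dual is $P=(\bigoplus_{\mathbb{N}}O)^\wedge_t$. The subcategory $\Nuc(O)$ of nuclear modules of Clausen--Scholze has the following properties, see \cite{And}, \cite[section 2]{AM}, \cite[section 7]{E25} and \cite[section 2.12]{Mann}.

(N1) It is rigid and is generated under colimits and shifts by $P$. For nuclear $X$ we have $R\on{Hom}(Q,X)=\Gamma(P\otimes X)$.

(N2) The symmetric monoidal functor $D(O)\to\Nuc(O)$ is fully faithful, and it is an equivalence on $t$-power torsion objects.

(N3) Tensor products and geometric realizations of connective $t$-complete solid modules are $t$-complete. Such a module is nuclear if it is discrete modulo $t$.

Let $\E_O$ and $\E_K=\Nuc(K_v)$ be the categories of modules over $O_v$ and $K_v$ in $\Nuc(O)$.

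\begin{lemma}\label{fredholm}
Every dualizable object of $\E_K$ is a finite sum of shifts of the unit.
\end{lemma}

\begin{proof}
A dualizable object $X$ is a compact solid $K_v$-module. Compact solid $K_v$-modules are the perfect modules over the graded ring $\on{End}(Q[t^{-1}])_v$. Hence $X$ is a retract of a finite cell object $Y$, represented by a $2$-periodic complex whose terms are finite sums of copies of $Q[t^{-1}]$.

The projector of $Y$ factors through $X$, so it comes from $\pi_0\Gamma(Y^\vee\otimes Y)$. By (N3) this is computed by a complex whose terms are finite sums of the space $\Gamma(P\otimes Q)[t^{-1}]$, which acts on the Banach space $P[t^{-1}]$ by norm limits of operators of finite rank. The transpose of the projector is therefore a chain endomorphism $e$ of the complex of Banach spaces $Y^\vee$ which is compact in each degree. By Riesz theory \cite{Serre}, the map $1-e$ has closed image and finite-dimensional kernel and cokernel in each degree. So its cofiber $X^\vee\oplus\Sigma X^\vee$ has finite-dimensional condensed homology, and the claim follows.
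\end{proof}

For a rigid category $\E$, let $\U:\on{Cat}^{\on{dual}}_\E\to\Mot(\E)$ be the universal finitary localizing invariant of dualizable $\E$-linear categories. It is symmetric monoidal, and $\Gamma\U(\C)=\Kth(\C)$. Smooth and proper categories are the dualizable objects of $\on{Cat}^{\on{dual}}_\E$, so they have dualizable motives. For a ring $R$ we write $\Mot(R)=\Mot(D(R))$, and for an algebra $B$ we write $\U(B)=\U(\Mod_B)$.

Efimov \cite{Erig} proves that $\Mot(\E)$ is rigid. Thus its unit is compact, it is generated by sequential colimits along trace-class maps, and the colimit functor $\Ind\Mot(\E)\to\Mot(\E)$ has a symmetric monoidal left adjoint $\hat y$. The functor $\hat y$ sends such a sequential colimit to the corresponding ind-object. Any exact symmetric monoidal functor $T:\Mot(\E)\to\D$ therefore has a \emph{refinement}
\[
T^{\on{ref}}=\Ind(T)\circ\hat y:\Mot(\E)\longrightarrow\Ind(\D).
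\]
It is symmetric monoidal, preserves colimits, and comes with a map $T^{\on{ref}}\to T$ which is an equivalence on dualizable objects.

Relative Hochschild homology is a symmetric monoidal colimit preserving functor $\Mot(\E)\to\E^{BS^1}$, see \cite{HSS}. For $M\in\Mot(\E_K)$ we put
\[
H(M)=\Gamma\HH(M/\E_K)\in D(K_v)^{BS^1}.
\]
It factors through the rationalization $\Mot(\E_K)_\Q$. By lemma \ref{fredholm}, $H$ is symmetric monoidal on dualizable objects, and sends them to perfect $K_v$-modules.

\begin{remark}\label{structure}
Homotopy fixed points identify $D(K_v)^{BS^1}$ with the symmetric monoidal category of $u$-complete modules over $K_v^{hS^1}$, see \cite{MNN}. The ring $\pi_*K_v^{hS^1}=K[[uv]][v^{\pm1}]$ is a complete graded discrete valuation ring. An object with perfect underlying module is therefore a finite sum of shifts of $K_v$ and of $m$ objects of the form $K_v/u^r$ with $r\geq1$. If its superdimension is $(a|b)$, then that of its Tate construction is $(a-m|b-m)$. The Tate construction is symmetric monoidal on such objects.
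\end{remark}

\section{Hochschild homology of nuclear modules}

Let $\E$ be rigid with multiplication $\mu$, and put $\Lambda(\E)=\mu\mu^R(1)\in\on{CAlg}(\E)$. Since $\E=\Mod_{\mu^R(1)}(\E\otimes\E)$, the loop category is
\[
\mathcal{L}\E=\E\otimes_{\E\otimes\E}\E=\Mod_{\Lambda(\E)}(\E).
\]
The self-duality of $\E$ has evaluation $\Gamma\mu$ and coevaluation $\mu^R(1)$. Hence $\Gamma(\Lambda(\E)\otimes X)$ is the trace of the endofunctor $X\otimes-$ of $\E$.

We use the categorified Chern character of \cite{HSS} and \cite{HSSS}. It sends a dualizable $\E$-linear category $\C$ to the trace $\ch(\C)\in\mathcal{L}\E$ of the monodromy automorphism of $\C\otimes_\E\mathcal{L}\E$. It is a symmetric monoidal finitary localizing invariant, compatible with base change in $\E$, and there are natural equivalences
\begin{equation}\label{grr}
\ch(\C)\otimes_{\Lambda(\E)}1\cong\HH(\C/\E),\qquad\Gamma\ch(\C)\cong\THH(\C).
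\end{equation}
The second one is the Riemann--Roch theorem \cite[Theorem 4.3]{HSSS} for $\on{Sp}\to\E$.

\begin{lemma}\label{products}
Let $\mathcal{A}$ be an ordinary $\Q$-linear additive category, and $M$ a bimodule with values in $\Q$-vector spaces. Then
\[
\HH_i\Bigl(\prod_{\mathbb{N}}\mathcal{A};\prod_{\mathbb{N}}M\Bigr)\longrightarrow\prod_{\mathbb{N}}\HH_i(\mathcal{A};M)
\]
is an isomorphism for all $i$, where Hochschild homology is taken over $\Q$.
\end{lemma}

\begin{proof}
For the split square zero extension, Goodwillie's theorem \cite{Good} gives a natural isomorphism $\Kth_{i+1}(\mathcal{A}\oplus M,M)\cong\on{HC}_i(\mathcal{A}\oplus M,M)$. The right hand side is graded by the number $w$ of factors $M$, and the part with $w=1$ is $\HH_i(\mathcal{A};M)$. The automorphism $2$ of $M$ acts by $2^w$ in weight $w$. So $\HH_i(\mathcal{A};M)$ is naturally the eigenspace with eigenvalue $2$ in $\Kth_{i+1}(\mathcal{A}\oplus M,M)$. We conclude because $K$-theory of additive categories commutes with products \cite{Carlsson}.
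\end{proof}

\begin{lemma}\label{complete}
The trace of the endofunctor $P\otimes-$ of $\Nuc(O)$ is $t$-complete.
\end{lemma}

\begin{proof}
Let $\mathcal{A}\subset\Nuc(O)$ be the full subcategory of completions of countably generated free modules. Its mapping spectra are discrete. Let $L:\Mod(\mathcal{A})\to\Nuc(O)$ be the colimit extension of the inclusion. Define a colimit preserving functor $s$ in the other direction by $s(X)(V)=\Gamma(V^\vee\otimes X)$, where $V^\vee$ is the solid dual.

We claim that the evaluation map $Ls\to\on{id}$ is an equivalence. By (N1) it suffices to check this on $P$. The module $P$ is the filtered union of the submodules $P_\alpha=(\bigoplus_nt^{\alpha_n}O)^\wedge_t$, where $\alpha$ runs over sequences of natural numbers tending to infinity. Each $P_\alpha$ lies in $\mathcal{A}$, and the inclusion $P_\alpha\to P_{\lfloor\alpha/2\rfloor}$ is trace-class. So the ind-systems $s(P_\alpha)$ and $\on{Hom}(-,P_\alpha)$ are isomorphic, and $Ls(P)=\colim P_\alpha=P$.

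By cyclicity, the trace of $P\otimes-$ is that of $s(P\otimes L(-))$ on $\Mod(\mathcal{A})$. This is $\HH(\mathcal{A};M)$ for $M(V,W)=\Gamma(V^\vee\otimes P\otimes W)$. By (N3), $M(V,W)$ is concentrated in degree $0$, and consists of the maps $V\to P\otimes W$ which have finitely many non-zero coordinates modulo each power of $t$.

Put $T=\HH_i(\mathcal{A};M)$. The completed direct sum $\prod_{n\geq0}\mathcal{A}\to\mathcal{A}$ is covered by the map of bimodules $(m_n)\mapsto\bigoplus_nt^nm_n$. By lemma \ref{products}, they induce an additive map $\sigma:\prod_{n\geq0}T\to T$ commuting with $t$. Splitting off the factor $n=0$ gives
\[
\sigma(x_0,x_1,\dots)=x_0+t\,\sigma(x_1,x_2,\dots).
\]
Consider the endomorphism $(y_n)\mapsto(y_n-ty_{n+1})$ of $\prod T$. It is surjective, since $y_n=\sigma(x_n,x_{n+1},\dots)$ defines a preimage of $(x_n)$. If $y$ is in its kernel, the displayed formula reads $\sigma(y)=y_0+\sigma(y)$. So $y_0=0$, and likewise $y_n=0$ for all $n$. Hence $T$ is derived $t$-complete.
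\end{proof}

\begin{proof}[Proof of theorem \ref{loops}]
Put $\Lambda_O=\Lambda(\Nuc(O))$. The functor $\iota:D(O)\to\Nuc(O)$ induces a map of algebras $\iota\HH(O/\Q)\to\Lambda_O$. Modulo $t$, its sections give the map between the traces of $O/t\otimes-$ on $D(O)$ and on $\Nuc(O)$. By (N2), the second endofunctor is $\iota\circ(O/t\otimes-)\circ\iota^R$, and $\iota^R\iota=\on{id}$. So the map is an equivalence modulo $t$, by cyclicity and (N2). Finally $R\on{Hom}(Q,\Lambda_O)=\Gamma(\Lambda_O\otimes P)$ is $t$-complete by lemma \ref{complete}, so $\Lambda_O$ is $t$-complete.
\end{proof}

\begin{corollary}\label{chB}
Let $B$ be an associative $O$-algebra which is free as a module, and $\widehat B$ its $t$-completion. Then $\ch(\Mod_{\widehat B})\cong\HH(B/\Q)^\wedge_t$ as $\Lambda_O$-modules.
\end{corollary}

\begin{proof}
The left hand side is the realization of a twisted cyclic bar construction with terms $\widehat B^{\otimes(k+1)}\otimes\Lambda_O$. It is $t$-complete by theorem \ref{loops} and (N3). It receives a map from $\ch(\Mod_{\iota B})=\HH(B/\Q)\otimes_{\HH(O/\Q)}\Lambda_O$, which is an equivalence modulo $t$ since $\iota B\to\widehat B$ is.
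\end{proof}

\section{Comparison with stable $K$-theory}

In this section we turn the non-vanishing of $H(M)$ into an identity between $K$-theory classes. Classes in $H(M)$ need not lift to $\THH(M)$, so we first construct an auxiliary motive which removes the obstruction.

Put $\Lambda=\Lambda(\E_K)$. By Zariski's local uniformization, $O$ is a filtered colimit of smooth $\Q$-algebras. So $\mathbb{L}=(\mathbb{L}_{O/\Q})^\wedge_t[t^{-1}]$ is a Banach space in degree $0$. We also have $\HH(\Q_v/\Q)=\Q_v\otimes\Q[\eta]$, where $\eta=dv/v$ is an exterior generator of degree $1$. Theorem \ref{loops}, (N3) and the Hochschild--Kostant--Rosenberg theorem give
\begin{equation}\label{lambda}
\Lambda=\on{Sym}_K(\Sigma\mathbb{L})_v\otimes\Q[\eta].
\end{equation}

Let $G=O^\times$. Every abelian group is a central subgroup of an acyclic group \cite{BDH}, and we choose such a group $\widetilde G\supset G$. Put
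\[
B=O\otimes_{\Z[G]}\Z[\widetilde G].
\]
This is a twisted group algebra of $\widetilde G/G$, so it is free over $O$.

The module $\Q=\Q[v]/v$ has class $0$ in $\Kth_0(\Q[v])$. Its class in the $K$-theory of $v$-torsion modules is therefore the boundary of some $\kappa\in\Kth_1(\Q_v)$. The Dennis trace of this boundary is non-zero, as one sees by forgetting the action of $v$. So the Dennis trace of $\kappa$ is a non-zero element of $\HH_1(\Q_v/\Q)=\Q\eta$, and after rescaling $\kappa$ rationally it is $\eta$.

\begin{definition}
Let $\Log=1\otimes_{\Q[\eta]}\Q\in\Mot(\Q_v)_\Q$, where $\eta$ acts on the unit by $\kappa$. We put
\[
\mathbf{B}=\U(\widehat B)\otimes\Log\in\Mot(\E_K)_\Q,
\]
with its unit map $1_{\mathbf{B}}:1\to\mathbf{B}$. Let $\Lambda'=\HH(O/\Q[G])^\wedge_t[t^{-1}]_v$, viewed as a commutative $\Lambda$-algebra with $\eta\mapsto0$.
\end{definition}

\begin{lemma}\label{acyclic}
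The map of $\Lambda$-modules $\ch(1_{\mathbf{B}}):\Lambda\to\ch(\mathbf{B})$ factors through $\Lambda'$.
\end{lemma}

\begin{proof}
The Hochschild homology of a group algebra is the complex of chains on the free loop space of the classifying space. In $\HH(\Q[\widetilde G])$, the components indexed by the central elements $g\in G$ form a direct summand over $\HH(\Q[G])=\Q[G]\otimes C_*(BG)$. This summand is $\Q[G]\otimes C_*(B\widetilde G)=\Q[G]$, since $\widetilde G$ is acyclic. Hence
\[
\HH(B/\Q)=\HH(O/\Q)\otimes_{\HH(\Q[G])}\HH(\Q[\widetilde G])
\]
has $\HH(O/\Q[G])$ as a direct summand containing the unit. Now apply corollary \ref{chB} and the formula $\ch(\Log)=\Lambda\otimes_{\Q[\eta]}\Q$.
\end{proof}

\begin{lemma}\label{free}
For a dualizable $\Lambda$-module $X$, we have $X\otimes_\Lambda\Lambda'\cong(X\otimes_\Lambda K_v)\otimes_{K_v}\Lambda'$.
\end{lemma}

\begin{proof}
Compact subsets of a Banach space are separable. So $\mathbb{L}$ is, as a condensed module, the filtered union of its closed subspaces $W$ of countable type. By \eqref{lambda}, $\Lambda$ is the filtered colimit of the algebras $\Lambda_W=\on{Sym}_K(\Sigma W)_v\otimes\Q[\eta]$. Since $X$ is a compact solid $\Lambda$-module, it is the base change of a $\Lambda_W$-module for some $W$. It suffices to show that the algebra map $\Lambda_W\to\Lambda'$ factors through the augmentation $\Lambda_W\to K_v$. As $\Lambda_W$ is a free algebra and $\eta\mapsto0$, we only have to show that $\Sigma W\to\Lambda'$ is null.

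Put $\mathbb{L}_G=(O\otimes_\Z G)^\wedge_t[t^{-1}]$. The map $\Sigma\mathbb{L}\to\Lambda'$ factors through the suspension of the completed cotangent complex of $O$ over $\Q[G]$ with $t$ inverted, which is the cofiber of $d\log:\mathbb{L}_G\to\mathbb{L}$. Every element of $O$ is a sum of two units, so $d\log$ is a surjection of Banach spaces. The space $W$ is finite-dimensional or isomorphic to $P[t^{-1}]$, see \cite[section 2.8]{BGR}. By the open mapping theorem, $W\to\mathbb{L}$ lifts to $\mathbb{L}_G$, and this gives the nullhomotopy.
\end{proof}

Let $D_n=\mathbb{S}\oplus\Sigma^n\mathbb{S}$ be the split square zero extension, and let $L_n=\Sigma^{-n-1}\widetilde\U(D_n)\in\Mot(\mathbb{S})$ be its shifted reduced motive. The identities $D_n=\mathbb{S}\times_{D_{n+1}}\mathbb{S}$ give maps $L_n\to L_{n+1}$. We need the Dundas--McCarthy theorem in the following form.

\begin{proposition}\label{DM}
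For $X\in\Mot(\mathbb{S})$, there is a natural equivalence $\colim_n\Kth(X\otimes L_n)\cong\THH(X)$.
\end{proposition}

\begin{proof}
Both sides preserve colimits, so it suffices to construct the equivalence for small idempotent complete stable categories $\C$. Let $\mathcal{M}_n$ be the category of pairs $(x\in\C,\ x\to\Sigma^{n+1}x)$. By \cite{HNS}, the colimit of $\Sigma^{-n-1}\widetilde\Kth(\mathcal{M}_n)$ is naturally $\THH(\C)$. The difference between connective and non-connective $K$-theory disappears in this colimit. The category $\C\otimes\on{Perf}(D_n)$ is the thick subcategory $\mathcal{N}_n\subset\mathcal{M}_n$ generated by the pairs $(x,0)$, see \cite{Raskin}. The transition map is induced by a commutative square with vertices $\mathcal{M}_n,\C,\C,\mathcal{M}_{n+1}$, in which both functors $\C\to\mathcal{M}_{n+1}$ land in the full subcategory $\mathcal{N}_{n+1}$. So it factors through $\Sigma^{-n-2}\widetilde\Kth(\mathcal{N}_{n+1})$, and the two colimits agree.
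\end{proof}

We fix compatible classes $\lambda_n\in\Kth_0(L_n)$, for all large $n\geq1$, which represent $1\in\THH_0(\mathbb{S})$.

\begin{proposition}\label{class}
Let $M\in\Mot(\E_K)_\Q$ be dualizable with $H(M)\neq0$. Then for some $n$, the map $1_{\mathbf{B}}\otimes\lambda_n:1\to\mathbf{B}\otimes L_n$ factors through
\[
\on{ev}\otimes\on{id}:M^\vee\otimes M\otimes\mathbf{B}\otimes L_n\longrightarrow\mathbf{B}\otimes L_n.
\]
\end{proposition}

\begin{proof}
By \eqref{grr} and lemmas \ref{fredholm} and \ref{free}, $\ch(M)\otimes_\Lambda\Lambda'$ is a non-empty finite sum of shifts of $\Lambda'$. Up to sign, the projector onto one summand is an element of $\pi_0\Gamma(\ch(M^\vee\otimes M)\otimes_\Lambda\Lambda')$ whose evaluation is $1$. By lemma \ref{acyclic} and \eqref{grr}, it gives a class in $\THH_0(M^\vee\otimes M\otimes\mathbf{B})$ whose evaluation in $\THH_0(\mathbf{B})$ is the image of $1\in\THH_0(\mathbb{S})$. Now apply proposition \ref{DM} to the underlying motives over $\mathbb{S}$. The class lifts to $\Kth_0(M^\vee\otimes M\otimes\mathbf{B}\otimes L_n)$ for some $n$, and after increasing $n$ its evaluation is $1_{\mathbf{B}}\otimes\lambda_n$.
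\end{proof}

\section{Reduction modulo $p$ of analytic motives}

Let $I$ be the set of pairs $i=(R_i,p_i)$, where $R_i\subset O$ is a finitely generated subring containing $t$, and $p_i$ is an odd prime such that $t$ is neither a unit nor a zero divisor in $S_i=R_i/p_i$. For a given subring $R$, all but finitely many primes qualify. Indeed, $(R/t)\otimes\Q\neq0$, so $(R/t)[1/m]$ is non-zero and free over $\Z[1/m]$ for some $m$ by generic freeness.

Choose an ultrafilter $\omega$ on $I$ containing all the sets $\{i:R_i\supset R\}$. The words ``almost all $i$'' refer to $\omega$. Since $\Q\subset O$, the primes $p_i$ tend to infinity along $\omega$. Let $\Pi=\prod_iS_i$, and let $S$ be the ultraproduct. Reduction defines a ring map $O\to S$.

For $N\geq1$, put
\[
E_{N,i}=\HH((S_i/t^N)/S_i)_v,\qquad\D_{N,i}=\Mod_{E_{N,i}}\bigl(D(S_{i,v})^{BS^1}\bigr).
\]
The homotopy of $E_{N,i}$ is concentrated in even degrees. Let $\D_N=\colim_{J\in\omega}\prod_{i\in J}\D_{N,i}$, and let $\V=\prod_N\D_N$. These are $\Q$-linear symmetric monoidal stable categories. Taking ultraproducts and products of underlying complexes, and extending by filtered colimits, gives functors $|-|$ from $\Ind(\D_N)$ and $\Ind(\V)$ to $D(\Z)^{BS^1}$. Since $\mathbb{CP}^{r-1}$ is finite, they satisfy $\Gamma(X/u^r)=|X|^{hS^1}/u^r$.

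If $R\subset O$ is a finitely generated subring containing $t$ and $Y\in\Mot(R_v)$, we have the object
\[
\HH_N(Y)=\bigl(\HH(Y/R_v)\otimes_{R_v}E_{N,i}\bigr)_i\in\D_N,
\]
whose components are defined for almost all $i$. We write $Y_O$ for the base change of $Y$ to $\E_O$.

\begin{lemma}\label{TN}
There are symmetric monoidal colimit preserving functors $T_N:\Mot(\E_O)\to\Ind(\D_N)$, factoring through reduction modulo $t^N$, together with the following natural maps.

(1) An $S^1$-equivariant $\Z$-linear map $\Gamma\HH(X/\E_O)\to|T_N(X)|$, which preserves the unit when $X=1$.

(2) For $Y\in\Mot(R_v)$ as above, a map $T_N(Y_O)\to\HH_N(Y)$, which is the identity when $Y=1$.
\end{lemma}

\begin{proof}
Let $T:\Mot(\Pi_v/t^N)\to\D_N$ send $Y$ to the family $\HH(Y_i/S_{i,v})$, where $Y_i$ is the base change of $Y$ to $S_{i,v}/t^N$. It is exact and symmetric monoidal. The ring $S$ is the filtered colimit of the direct factors $\Pi_J=\prod_{i\in J}S_i$ of $\Pi$, for $J\in\omega$. The motives of the rings $\Pi_{J,v}/t^N$ are dualizable, and $T$ sends them to the unit. So $T^{\on{ref}}$ sends $\U(S_v/t^N)$ to the unit. Since $S$ is an idempotent $\Pi$-algebra, restriction of scalars followed by $T^{\on{ref}}$ is symmetric monoidal on $\Mot(S_v/t^N)$. We define $T_N$ by precomposing it with base change along
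\[
\E_O\longrightarrow D(O_v/t^N)\longrightarrow D(S_v/t^N).
\]

For (2), take $J=\{i:R_i\supset R\}$, and let $Y_J$ be the base change of $Y$ to $\Pi_{J,v}/t^N$. Then $T_N(Y_O)=T^{\on{ref}}(Y_J)$ maps to $T(Y_J)=\HH_N(Y)$.

For (1), there is a natural map $\HH(Y/\Pi_v)\to|T(Y)|$ whose source preserves colimits. Evaluating it on $\hat y(Y)$ lifts it to $|T^{\on{ref}}(Y)|$. For $S_v$-linear $Y$ the source is $\HH(Y/S_v)$. We obtain $\HH(X_N/O_v)\to|T_N(X)|$, where $X_N$ is the reduction of $X$ modulo $t^N$.

It remains to map $\Gamma\HH(X/\E_O)$ to $\HH(X_N/O_v)$. Let $\widehat D$ be the category of $t$-complete $O_v$-modules. By (N2) we have $\E_O\otimes_{D(O_v)}\widehat D=\widehat D$. So the base changes of an $\E_O$-linear category to $\widehat D$ over $\E_O$ and over $D(O_v)$ agree. Since traces commute with symmetric monoidal functors, $\HH(X/\E_O)$ and $\HH(X/O_v)$ have the same $t$-completion, equivariantly. This completion maps to $\HH(X_N/O_v)$, which is $t$-complete because its underlying complex is an $O/t^N$-module.
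\end{proof}

We refine a second time. This will make our estimates independent of $N$.

\begin{definition}
Let $\widehat T$ be the refinement of $(T_N)_N:\Mot(\E_O)\to\prod_N\Ind(\D_N)$.
\end{definition}

A trace-class map in $\Ind(\D_N)$ factors through an object of $\D_N$, because the unit is compact. So $(T_N)_N$ sends trace-class maps to maps factoring through $\V$. It follows that $\widehat T$ takes values in $\Ind(\V)$.

\begin{lemma}\label{transfer}
Let $x:1\to X$ be a map in $\Mot(\E_O)$ whose Chern character in $\pi_0(\Gamma\HH(X/\E_O))^{hS^1}$ is killed by $u^j$. Then $u^j\widehat T(x)$ is divisible by $u^r$ for every $r$.
\end{lemma}

\begin{proof}
The source of the map $\Gamma\HH(X/\E_O)\to\prod_N|T_N(X)|$ of lemma \ref{TN} (1) preserves colimits. As before, it lifts to $|\widehat T(X)|$. We obtain a natural map
\[
(\Gamma\HH(X/\E_O))^{hS^1}\longrightarrow|\widehat T(X)|^{hS^1}/u^r=\Gamma(\widehat T(X)/u^r)
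\]
which commutes with $u$ and preserves the unit when $X=1$. By naturality it sends the Chern character of $x$ to $\widehat T(x)$ modulo $u^r$.
\end{proof}

\begin{definition}
Let $\J\subset\V$ consist of the objects $Z$ for which there is an integer $c$ with the following property: for every $N$ and almost all $i$, multiplication by $t^c$ is null on $Z_{N,i}$ as a non-equivariant $E_{N,i}$-module. This is a thick tensor ideal. Let
\[
F:\Mot(\E_O)\longrightarrow\Ind(\V/\J)
\]
be the functor induced by $\widehat T$.
\end{definition}

\begin{lemma}\label{generic}
The map $F(1)\to F(\U(\E_K))$ is an equivalence. Hence $F$ factors through a symmetric monoidal colimit preserving functor on $\Mot(\E_K)_\Q$.
\end{lemma}

\begin{proof}
The fiber $\epsilon:X\to1$ of $1\to\U(\E_K)$ is the base change of the motive of $t$-power torsion $\Z[t]$-modules. These are the modules over $C=R\on{End}_{\Z[t]}(\Z)$. Write $C$ as a filtered colimit of compact associative $\Z[t]$-algebras $C_\alpha$. We may assume that $t=0$ in $\pi_0C_\alpha$.

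Compact algebras are smooth \cite{TV}, so $\HH(C_\alpha/\Z[t])$ lies in the thick subcategory of $D(\Z[t])$ generated by $C_\alpha$. A power of $t$ is therefore null on it, and $(\HH_N(C_{\alpha,v}))_N\in\J$. By lemma \ref{TN} (2), $\widehat T(\epsilon)$ factors through the filtered colimit of these objects. Thus $F(\epsilon)=0$. Since $\epsilon\otimes\on{id}_X$ is an equivalence, $F(X)=0$.

The second claim follows by restriction of scalars, because $\E_K$ is idempotent over $\E_O$ and $\V$ is $\Q$-linear.
\end{proof}

\begin{proposition}\label{nilpotent}
Let $M\in\Mot(\E_K)_\Q$ be dualizable with $H(M)^{tS^1}=0$. Then a power of $u$ is null on $F(M)$.
\end{proposition}

\begin{proof}
By remark \ref{structure}, some $u^j$ kills the identity of $H(M)$, which is the Chern character of the coevaluation $1\to M^\vee\otimes M$. By lemma \ref{transfer}, there is a map $f:F(M)\to\Sigma^{-2}F(M)$ with
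\[
u^j(1-uf)=0.
\]
It suffices to show that the cofiber $Y$ of $1-uf$ vanishes. We have $Y/u=0$, because $u$ is central and acts nilpotently on $F(M)/u$. By lemma \ref{generic}, $F(M)$ is dualizable and hence compact. So $Y$ is compact, and $Y\oplus\Sigma Y$ is the image of an object $Z\in\V$. Then $Z/u\in\J$. Non-equivariantly $Z/u=Z\oplus\Sigma^{-1}Z$, so $Z\in\J$ and $Y=0$.
\end{proof}

\section{Cyclic homology in characteristic $p$}

We need two computations. The first says that the Chern character of $\lambda_n$ is not $u$-torsion modulo $p$, and that its $u$-adic order is at most linear in $p$. We write $\HH(L_n;\F_p)$ for the Hochschild homology over $\F_p$ of the base change of $L_n$.

\begin{lemma}\label{frobenius}
Fix $n$. For all but finitely many primes $p$, there are an integer $0\leq a\leq p(n+1)/2$ and an $S^1$-equivariant map $\HH(L_n;\F_p)\to\Sigma^{2a}\F_p$ which sends the Chern character of $\lambda_n$ to $u^a$.
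\end{lemma}

\begin{proof}
The ring $D_n$ is the suspension spectrum of the square zero pointed monoid $S^0\vee S^n$. So $\THH(D_n)=\bigoplus_{w\geq0}\Sigma^\infty X_w$, where $X_w$ is the part of weight $w$ of the cyclic bar construction. For $w\geq1$ it is the finite complex $S^1_+\wedge_{C_w}S^{V_w}$, where $V_w$ is a representation of dimension $w(n+1)-1$. The cyclotomic Frobenius $\varphi_p$ multiplies weights by $p$, and in weight $1$ it is induced by the homeomorphism $X_1\cong X_p^{C_p}$. See \cite{HM} and \cite[section IV.3]{NS}.

View $\lambda_n$ as an element of $\widetilde\Kth_{n+1}(D_n)$. Its image in $\widetilde\Kth_{n+1}(D_n\otimes\Q)$ is non-zero, since it represents $1\in\THH_0(\Q)$. By Goodwillie's theorem, the Dennis trace identifies this group with $\widetilde{H}_{n+1}(X_1;\Q)=\Q\,d\epsilon$. So for almost all $p$, the Dennis trace of $\lambda_n$ has non-zero image in $\widetilde H_{n+1}(X_1;\F_p)$. The composite
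\[
\F_p\otimes X_1\longrightarrow(\F_p\otimes X_p^{C_p})^{tC_p}\longrightarrow(\F_p\otimes X_p)^{tC_p}
\]
is injective on homotopy groups. Indeed, the first map is split injective, and the second is an equivalence because $X_p$ is obtained from its fixed points by attaching finitely many free cells.

On classes coming from $K$-theory, $\varphi_p$ agrees with the canonical map. Hence the component of weight $p$ of the Chern character,
\[
h\in\pi_{n+1}(\F_p\otimes X_p)^{hS^1},
\]
has non-zero image in $(\F_p\otimes X_p)^{tC_p}$. As $u$ is invertible there, $h$ is not $u$-torsion.

For odd $p$, the homology of $\F_p\otimes X_p$ is one-dimensional in the degrees $p(n+1)-1$ and $p(n+1)$, and zero otherwise. Its circle action is therefore either induced or trivial, and the existence of $h$ shows that it is trivial. So $h$ is $u^a$ times a generator, of degree $n+1+2a\leq p(n+1)$. Projection onto this generator gives the required map.
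\end{proof}

The second computation is the gain of precision.

\begin{lemma}\label{precision}
Let $p=p_i$. If $t^bu^m$ is divisible by $u^{m+p}$ in $\pi_*E_{N,i}^{hS^1}$, then $b\geq Np$.
\end{lemma}

\begin{proof}
Since $E_{N,i}$ is even, $u$ is not a zero divisor. So $t^b=0$ in $\pi_0(E_{N,i}^{hS^1}/u^p)$. This group has $\pi_0(\HH((S_i/t^N)/S_i)^{hS^1}/u^p)$ as a direct summand, containing the unit.

Resolve $S_i/t^N$ by the Koszul algebra $S_i[\theta]$ with $d\theta=t^N$. Its normalized Hochschild complex has the basis $\gamma_s=1\otimes\theta^{\otimes s}$ and $\theta\gamma_s$, for $s\geq0$. Up to sign, the differential sends $\theta\gamma_s$ to $t^N\gamma_s$, and the Connes operator sends it to $(s+1)\gamma_{s+1}$. The summand is thus generated by the classes $u^s\gamma_s$ for $s<p$, with the relations
\[
t^Nu^s\gamma_s=\pm(s+1)u^{s+1}\gamma_{s+1}\quad(s<p-1),\qquad t^Nu^{p-1}\gamma_{p-1}=0.
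\]
So it is $S_i/t^{Np}$, generated by $1$. Since $t$ is neither a unit nor a zero divisor in $S_i$, we get $b\geq Np$.
\end{proof}

\section{Degeneration}

\begin{theorem}\label{conservative}
Let $M\in\Mot(\E_K)_\Q$ be dualizable. If $H(M)^{tS^1}=0$, then $H(M)=0$.
\end{theorem}

\begin{proof}
Suppose that $H(M)\neq0$. Choose $n$ as in proposition \ref{class}. By proposition \ref{nilpotent}, some $u^j$ is null on $F(M)$, and hence on $F(M^\vee\otimes M\otimes\mathbf{B}\otimes L_n)$. Therefore
\[
u^jF(1_{\mathbf{B}}\otimes\lambda_n)=0.
\]
The endomorphisms of the unit of $\V$ are concentrated in even degrees, so $\widehat T(\kappa)=0$ and the unit map $1\to F(\Log)$ has a retraction. We may thus drop the factor $\Log$. The remaining class $1_{\widehat B}\otimes\lambda_n$ is defined over $\E_O$, and we conclude that $u^j\widehat T(1_{\widehat B}\otimes\lambda_n)$ factors as
\begin{equation}\label{factor}
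\Sigma^{-2j}1\longrightarrow Z\longrightarrow\widehat T(\U(\widehat B)\otimes L_n)
\end{equation}
with $Z\in\J$. Let $c$ be an exponent for $Z$ as in the definition of $\J$. Only now do we choose the precision. We fix
\[
N>c(n+5)/2.
\]

Next we pass to a finitely generated ring. Pairs consisting of a group and a homomorphism from an abelian group to its centre are filtered colimits of finitely presented pairs. Replacing the abelian groups by their images, we write $G\subset\widetilde G$ as a filtered colimit of central inclusions $G_\alpha\subset\widetilde G_\alpha$ with $G_\alpha$ finitely generated. Let $R_\alpha\subset O$ be generated by $t$ and the image of $G_\alpha$, and put $B_\alpha=R_\alpha\otimes_{\Z[G_\alpha]}\Z[\widetilde G_\alpha]$. Then $B=\colim B_\alpha\otimes_{R_\alpha}O$. The coefficient of the identity coset is a trace $B_\alpha\to R_\alpha$. It gives an $S^1$-equivariant map
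\begin{equation}\label{trace}
\HH(B_\alpha/R_\alpha)\longrightarrow\HH_0(B_\alpha/R_\alpha)\longrightarrow R_\alpha
\end{equation}
which sends $1$ to $1$.

Compose \eqref{factor} with $\widehat T\to T_N$. Since $T_N$ only depends on the reduction modulo $t^N$, the new target is the filtered colimit of the objects $T_N((\U(B_\alpha)\otimes L_n)_O)$. Both $1$ and $Z_N$ are compact in $\Ind(\D_N)$, so the factorization already exists for some $\alpha$. Now compose with the maps of lemma \ref{TN} (2), of \eqref{trace} and of lemma \ref{frobenius}. For almost all $i$, writing $p=p_i$, we obtain equivariant maps
\[
\Sigma^{-2j}E_{N,i}\longrightarrow Z_{N,i}\longrightarrow\Sigma^{2a}E_{N,i}
\]
whose composite is $u^{j+a}$, where $a\leq p(n+1)/2$. We choose such an $i$ for which also $p\geq j$ and $t^c$ is non-equivariantly null on $Z_{N,i}$.

Put $k=j+a+p$. The complex $Z_{N,i}^{hS^1}/u^k$ is an iterated extension of $k$ shifts of $Z_{N,i}$, so its homotopy groups are killed by $t^{ck}$. Hence $t^{ck}u^{j+a}$ is divisible by $u^k$ in $\pi_*E_{N,i}^{hS^1}$. Lemma \ref{precision} gives
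\[
Np\leq ck\leq cp(n+5)/2,
\]
which contradicts the choice of $N$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
First let $R=K_v$, and let $M$ be the rationalized motive of $\C$. Then $H(M)$ is perfect by lemma \ref{fredholm}. Let $(a|b)$ and $m$ be as in remark \ref{structure}. We have to show that $m=0$.

Recall from \cite[section 1]{Deligne} that a Schur functor $S^\nu$ kills a super vector space of dimension $(a|b)$ if and only if the diagram $\nu$ contains the box $(a+1,b+1)$. Suppose that $m>0$, and let $\nu$ be the rectangle with $a-m+1$ rows and $b-m+1$ columns. The motive $S^\nu M$ is dualizable, since it is a direct summand of a tensor power of $M$. As $H(-)$ and $H(-)^{tS^1}$ are symmetric monoidal on dualizable motives, we have
\[
H(S^\nu M)^{tS^1}=S^\nu\bigl(H(M)^{tS^1}\bigr)=0,\qquad H(S^\nu M)=S^\nu H(M)\neq0.
\]
This contradicts theorem \ref{conservative}, and proves (1) for $R=K_v$.

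Now let $R=K$. Base change to $K_v$ shows that $\HH(\C/K)$ is finite-dimensional. As an equivariant complex it is then a finite sum of shifts of $K$ and of objects $K/u^r$. A summand of the second kind would survive base change to $K_v$, so there is none.

For (2), the cofiber of the induced map of motives is dualizable, so its negative cyclic homology is free by (1). The cokernel in question is a submodule of it, and $\pi_*R^{hS^1}$ is a graded principal ideal domain.
\end{proof}

The passage to families follows Deligne's length argument, with Goodwillie's nil-invariance of periodic cyclic homology in place of the Poincar\'e lemma.

\begin{proof}[Proof of theorem \ref{families}]
The complex $H=\HH(\C/A)$ is dualizable in $\Nuc(A)$, hence perfect \cite{And}. Suppose first that $A$ is Artinian local with maximal ideal $\mathfrak{m}$. Replacing $K$ by the coefficient field of $A$, we may assume that $A/\mathfrak{m}=K$. Put $H_0=H\otimes_AK$. It has trivial circle action by theorem \ref{main}.

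The complex $X=\HH(\C/K)$ is a dualizable module over $\HH(A/K)$. In particular it is bounded below. It satisfies $X\otimes_{\HH(A/K)}A=H$ equivariantly. The $\mathfrak{m}$-adic filtration induces a filtration of $\HH(A/K)$ whose terms have connectivity tending to infinity. Its graded piece of degree $s$ is the part of weight $s$ of $\HH(\on{gr}A/K)$, which has vanishing Tate construction for $s>0$ by the Euler derivation. Tensoring with $X$, we obtain a filtration of $X$ whose graded pieces are these complexes tensored with $H_0$. The connectivity of its terms again tends to infinity, so the Tate construction commutes with the limit. Hence $X^{tS^1}\cong H_0^{tS^1}$.

This equivalence factors through $H^{tS^1}$. The resulting map $A\otimes_KH_0^{tS^1}\to H^{tS^1}$ is an equivalence, as one checks on the graded pieces of the $\mathfrak{m}$-adic filtration. Taking total dimensions over $K$, respectively over $K[u^{\pm1}]$, gives
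\[
\dim A\cdot\dim\pi_*H_0=\dim\pi_*H^{tS^1}\leq\dim\pi_*H\leq\dim A\cdot\dim\pi_*H_0.
\]
So both inequalities are equalities. The first says that \eqref{tate} degenerates. The second says that the minimal free complex representing $H$ has zero differential.

For general $A$, apply this to all the quotients $A/\mathfrak{m}^r$ with $\mathfrak{m}$ maximal. By Krull's intersection theorem, the minimal complex of $H$ at every maximal ideal has zero differential. So the modules $\HH_i(\C/A)$ are finite projective and commute with base change. The first non-zero differential of \eqref{tate}, if there were one, would be an $A$-linear map between such modules which vanishes modulo every $\mathfrak{m}^r$. This is impossible.
\end{proof}

\end{document}
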